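# The speed and shape of the fitness wave in a large asexual population

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-run speed of evolution in the Moran model with additive selection and a general law of mutational effects. One formula, with an error bound uniform in the parameters, covers rare and frequent beneficial mutations, Brownian mutation and Muller's ratchet. For a fixed mutation rate and a fixed effect $s$, the speed is asymptotic to $2s^2\log N/(\log\log N)^2$. For fixed parameters we also prove that the fitness distribution is asymptotically Gaussian, and we identify the law of the mutations that fix. The main tool is an inequality for the area under the logarithm of the fitness profile.

## 1. The problem and previous results

A population consists of $N$ individuals with fitnesses $X_1,\dots,X_N\in\mathbb R$. It evolves by two mechanisms.

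* **Mutation.** Each $X_j$ independently performs a Brownian motion of variance $\sigma^2\ge0$ and makes jumps of size $z$ at rate $\nu(dz)$. Here $\nu$ is a finite measure on $\mathbb R\setminus\{0\}$, and $(\sigma,\nu)\ne(0,0)$.
* **Reproduction.** For each ordered pair $(i,j)$, a copy of $i$ replaces $j$ at rate $\big(1+(X_i-X_j)_+\big)/N$. The two terms are called resampling and selection.

For $\sigma=0$ and $\nu=U_b\delta_s+U_d\delta_{-s}$, this is the model of Yu, Etheridge and Cuthbertson [YEC]. Write $m$ for the mean of the $X_j$, $\operatorname{var}$ for their empirical variance, and $\lambda=\max_jX_j-m$ for the *lead*. The central problem is to find the speed $v=\lim_{t\to\infty}m_t/t$ and the shape of the moving population.

There are detailed nonrigorous predictions for Brownian mutation [TLK, CKL], for mutations of one size [RWC, DF, RBW], and for general $\nu$ [G+, F]. The best rigorous results I know are the following.

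* Durrett and Mayberry [DM] obtained travelling waves in a related Moran model with mutation rate $N^{-1/\alpha}$, where a bounded number of types coexist.
* Schweinsberg [S] obtained the sharp speed and the genealogy in a related model with a growing number of types. His assumptions require very rare beneficial mutations, in particular $\log N\ll\log^2(s/U_b)$. He notes that the precise speed for fixed parameters is open.
* For fixed parameters, [YEC] proved $v\ge(\log N)^{1-\delta}$ for every $\delta>0$ and large $N$. Kelly proved an upper bound of the conjectured order $\log N/(\log\log N)^2$ [K1], and a lower bound of that order for the maximal fitness on bounded time intervals [K2].
* Gaussian profiles were proved in [RS, LS] for branching Brownian motions in which the speed is prescribed and the population size is not regulated.
* For Muller's ratchet, where all mutations are deleterious, the click rate is known in a regime of the "tournament" variant [ISW]. For fitness-proportional selection it is described as open in [ISW, HPW]. The latter paper gives a small-noise expansion on a fixed time interval.

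## 2. Results

Call $p>0$ *admissible* if $\int z^2(1+e^{pz})\,\nu(dz)<\infty$. We assume that some $p$ is admissible. Define
$$H(p)=\frac{\sigma^2p^2}2+\int(e^{pz}-1-pz)\,\nu(dz),$$
$$q(p)=pH'(p)-H(p),\qquad S(p)=\frac12\int_0^py^2H''(y)\,dy,\qquad I(p)=\int_0^pH(y)\,dy .$$

By Lemma 5 below, the population seen from its mean has a unique stationary law. Throughout, $\mathbb E$ refers to the stationary process with $m_0=0$. From every initial state, almost surely,
$$v=\int z\,\nu(dz)+V,\qquad\text{where } V=\mathbb E\operatorname{var}.$$
So the problem is to find $V$. Define $T$ and $L$ by
$$S(T)+\log(1+T)=\log N,\qquad L=S(T). \tag{1}$$

**Theorem 1 (speed, profile and lead).** For each $A\ge2$ there is a constant $C$, depending only on $A$, with the following property. Suppose that (1) holds with $L\ge C$, and that some admissible $R>T$ satisfies
$$S(R)\ge(1+A^{-1})L,\qquad R^2H'(R)\le AL,\qquad \gamma:=\frac{R^3}{L^2}\int z^2|e^{Rz}-1|\,\nu(dz)\le1. \tag{2}$$
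Put $\eta=L^{-1/8}+\gamma^{1/2}$. Then:

(a) $\;|V-H'(T)|\le C\eta\,H'(T)$.

(b) For $0\le p\le T$,
$$0\le \mathbb E\log\Big(\frac1N\sum_je^{p(X_j-m)}\Big)-\frac{Vp^2}{2}+I(p)\le C\eta L .$$

(c) If $T\le L$, then $\mathbb E(\lambda-q(T))^2\le C(\eta L/T)^2$. Note that $q(T)\ge2L/T$.

The parameters $\sigma$ and $\nu$ may depend on $N$ in any way. The first two conditions in (2) are regularity conditions. For mutations of one size, $1/\gamma$ is comparable to the number of mutations separating the edge of the wave from the mean.

**Corollary 2.** Let $N\to\infty$. Take $\sigma=0$ except in (iii).

(i) *Fixed parameters.* If $\nu$ is fixed and compactly supported, and $s=\max\operatorname{supp}\nu>0$, then
$$v\sim\frac{2s^2\log N}{(\log\log N)^2}.$$
For $\nu=U_b\delta_s+U_d\delta_{-s}$ we have, more precisely,
$$\frac{v}{2s^2}\Big[\log^2\frac{v}{esU_b}+1\Big]=\log N+O\big((\log N)^{7/8}\big).$$

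(ii) *The Desai–Fisher regime.* Let $\nu=U\delta_s$, where $U\le s\le1$ may depend on $N$. If $\log(Ns)/\log(es/U)\to\infty$, then
$$v\sim\frac{2s^2\log(Ns)}{\log^2\big((s/U)\log(Ns)\big)}.$$

(iii) *Brownian mutation.* If $\nu=0$, $\sigma\le1$ and $N\sigma^{2/3}\to\infty$, then
$$v\sim\sigma^{4/3}\big(6\log(N\sigma^{2/3})\big)^{1/3}.$$

(iv) *Muller's ratchet.* Let $\nu=U\delta_{-s}$, with $s\le1$, $Ns\to\infty$ and $(s/U)\log(Ns)\to\zeta\in(0,\infty)$. The click rate $-v/s$ equals $(c+o(1))U$. Here $c=0$ if $\zeta\ge1$, and otherwise $c\in(0,1)$ solves
$$1-\frac c2\Big(\log^2\frac ec+1\Big)=\zeta .$$

(v) *Exponential effects.* If $\nu(dz)=(U/s)e^{-z/s}\mathbf 1_{z>0}\,dz$ is fixed, then $v\sim2s^2\log N$.

Part (i) settles the problem of [YEC, K1], with the sharp constant. The parameter range in (ii) contains that of [S]. Parts (i)–(iv) prove the leading-order predictions of [TLK, CKL, RWC, DF, RBW].

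**Theorem 3 (Gaussian shape).** Fix $\sigma$ and a compactly supported $\nu$, with $\sigma>0$ or $\nu(0,\infty)>0$. In stationarity, as $N\to\infty$, the empirical distribution of $(X_j-m)/\sqrt V$ converges weakly, in probability, to the standard normal law. Moreover $\operatorname{var}/V\to1$ in mean.

When $\sigma=0$, let $F(B)$ be the long-run rate at which mutations with effect in $B$ become fixed. Put $\nu_T(dz)=e^{Tz}\nu(dz)$.

**Theorem 4 (which mutations fix).** Under the hypotheses of Theorem 1(c) with $\sigma=0$, every Borel set $B$ satisfies
$$|F(B)-\nu_T(B)|\le C\big(\Delta+\sqrt{\Delta\,\nu_T(B)}\big),\qquad \Delta=\eta L/T.$$
In the setting of Corollary 2(i), $\|F-\nu_T\|_{TV}=o(\nu_T(\mathbb R))$.

In this averaged sense, a mutation of effect $z$ fixes with probability $e^{Tz}/N$. We do not treat the genealogy, and we make no attempt to optimize the exponent $1/8$.

**Idea of the proof.** Consider the area under the graph of $x\mapsto\log\#\{j:X_j\ge x\}$. In stationarity it grows at mean rate about $LV$. Selection contributes at least about $\lambda^2/2$ to this rate. The contribution of mutation can be bounded below in terms of the cumulant generating function of the population. The resulting terms form a perfect square, and up to errors we get
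$$\tfrac12\,\mathbb E(\lambda-q(r))^2\le\big(V-H'(r)\big)\big(L-S(r)\big)\quad\text{for every } r .$$
The second factor changes sign at $r=T$, so the first must change sign there too. No stability analysis of the wave is needed.

The generating-function identity (5) below is classical, and the relations $V\approx H'(T)$ and $\lambda\approx q(T)$ appear in the heuristic analysis of [F]. To my knowledge the area inequality is new.

## 3. Stationarity

Adding a common drift to all $X_j$ does not affect reproduction. From now on we subtract the drift $\int z\,\nu(dz)$. The mutation process then has Laplace exponent $H$, and the speed is $V$.

In Sections 3 and 4 we allow a general resampling rate $\rho>0$, so that $i$ replaces $j$ at rate $(\rho+(X_i-X_j)_+)/N$. Let $\mathcal A$ be the generator.

Pairing $(i,j)$ with $(j,i)$ shows that, for any numbers $y_i$,
$$\frac1N\sum_{i,j}(X_i-X_j)_+(y_i-y_j)=\sum_i(X_i-m)y_i,\qquad \sum_{i,j}(y_i-y_j)=0. \tag{3}$$
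In particular $\mathcal Am=\operatorname{var}$. We will also use
$$I(p)=S(p)-pq(p)+\tfrac12p^2H'(p),\qquad \int_0^rH''I\,dp=H'(r)S(r)-\tfrac12q(r)^2. \tag{4}$$
The first identity is Taylor's formula $I(p)=\frac12\int_0^p(p-y)^2H''(y)\,dy$. The second follows from it by differentiating in $r$.

Put $\Psi(p)=\log\sum_je^{pX_j}$ and $w_j=e^{pX_j-\Psi(p)}$, so that $\Psi'(p)=\sum_jw_jX_j$. By (3),
$$\mathcal Ae^{\Psi(p)}=e^{\Psi(p)}\big(\Psi'(p)-m+H(p)\big). \tag{5}$$
The contribution of resampling to $\mathcal A\Psi(p)$ is
$$\frac{\rho}{2N}\sum_{i,j}\log\big(1-(w_i-w_j)^2\big)\le-\rho\Big(\sum_jw_j^2-\frac1N\Big).$$
Applying concavity of the logarithm to the other contributions gives
$$\mathcal A\Psi(p)\le\Psi'(p)-m+H(p)-\rho\Big(\sum_jw_j^2-\frac1N\Big). \tag{6}$$

**Lemma 5.** The centred process $(X_j-m)_j$ is positive Harris recurrent, $V=\mathbb E\operatorname{var}$ is finite, and $m_t/t\to V$ almost surely. Suppose $\Phi\in C^2(\mathbb R^N)$ has bounded first and second derivatives, and $\Phi(X+a\mathbf 1)=\Phi(X)+\kappa a$ for all $a$. Then $\mathbb E\mathcal A\Phi=\kappa V$.

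*Proof.* Fix an admissible $p$. The function $\Psi(p)/p-m$ is at least $\lambda$, so it has compact sublevel sets on the centred space. Since $\Psi'(p)-m\le\sqrt{N\operatorname{var}}$, (6) gives
$$\mathcal A(\Psi(p)/p-m)\le\text{const}-\tfrac12\operatorname{var}.$$

Bounded sets are small sets. Indeed, if $\sigma=0$, then with probability bounded below the only events in unit time are that individual 1 replaces all the others. If $\sigma>0$, the event that no jump or replacement occurs gives a transition density bounded below on a fixed ball. The Foster–Lyapunov criteria [MT, Theorems 2.1 and 4.2] now give nonexplosion, positive Harris recurrence and $V<\infty$.

The jumps of $\Phi(X_t)$ have expected total size at most $\text{const}\cdot(1+V)$ per unit time. Hence $\Phi(X_t)-\int_0^t\mathcal A\Phi$ is a true martingale. The case $\Phi=m$ gives $\mathbb Em_t=Vt$, and the ergodic theorem gives $m_t/t\to V$. In general $\Phi-\kappa m$ is stationary and integrable, which proves the last claim. ∎

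Define
$$u(p)=\mathbb E[\Psi(p)-pm]-\log N-\tfrac12Vp^2+I(p).$$
This is the quantity in Theorem 1(b). Lemma 5 and (6) give
$$u(0)=0,\qquad u'(p)=\mathbb E[\Psi'(p)-m]+H(p)-pV\ \ge\ \rho\,\mathbb E\Big[\sum_jw_j^2-\frac1N\Big]\ \ge0. \tag{7}$$

## 4. The area inequality

In Sections 4 and 5, $C$ denotes constants depending only on $A$.

**Proposition 6.** Let $L=\log(N/(1+\rho))$ be sufficiently large in terms of $A$. Let $R\in[1,A]$ be admissible, with $H'(R)\le AL$, and define $\gamma$ by the formula in (2). Put $\varepsilon=L^{-1/4}$ and $W=V+L$. There is a function $D\ge0$ of the centred state such that, for all $r\in[0,R]$,
$$\tfrac12\mathbb E(D-q(r))^2+\int_0^rH''u\,dp\le\big(V-H'(r)\big)\big(L-S(r)\big)+C\varepsilon LW+\gamma L^2. \tag{8}$$
If $\rho\le L$, then also $\mathbb E(\lambda-D)^2\le C\sqrt L\,W$.

*Proof.* Set
$$\delta=\varepsilon L,\qquad K=(1+\rho/L)\sqrt L,\qquad \Lambda=\log(1+N/K).$$
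Then $1/K\le\varepsilon^2$ and $\rho/(K\delta)\le\varepsilon$. Both $\Lambda$ and $\log(N/K)$ equal $L+O(\log L)$.

Choose a smooth nondecreasing $\varphi$ with $\varphi=0$ on $(-\infty,-\delta]$, $\varphi=1$ on $[0,\infty)$, and $\varphi'\le2/\delta\le1$. Write
$$\varphi_j=\varphi(X_j-x),\qquad n(x)=\sum_j\varphi_j,\qquad Q(x)=\sum_j(X_j-m)\varphi_j .$$
The function $n$ is nonincreasing, and $n(x)\ge\#\{j:X_j\ge x\}$. By (3), and because $\varphi_j>0$ implies $X_j>x-\delta$,
$$Q(x)\ge(x-m-\delta)_+\,n(x). \tag{9}$$

**Step 1: the drift of the area.** Let $f$ be either of the functions
$$f_1(n)=\log(1+n/K),\qquad f_2(n)=n/(K+n).$$
Both are increasing and concave, with $|f''|\le2f'/K$. By Taylor's formula,
$$f(n+a)-f(n)\ge f'(n)\,(a-2a^2/K)\qquad(|a|\le1,\ \ n\ge0,\ \ n+a\ge0). \tag{10}$$
The area
$$\Phi_f=\int\big[f(n(x))-f(N)\mathbf 1_{x<0}\big]\,dx$$
satisfies the hypotheses of Lemma 5 with $\kappa=f(N)$. Put $d_z(x)=n(x-z)-n(x)$, and define the nonnegative quantities
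$$e_z(x)=f'(n(x))\,d_z(x)-\big[f(n(x-z))-f(n(x))\big],$$
$$\mathrm{Sel}_f=\int f'(n)\,Q\,dx,\qquad \mathrm{Mut}_f=\frac{\sigma^2}2\int|f''(n)|\,n'^2\,dx+\iint e_z\,dx\,\nu(dz).$$
We bound the four contributions to $\mathcal A\Phi_f$ from below.

*Selection.* Replacing $j$ by a fitter $i$ raises $n(x)$ by $\varphi_i-\varphi_j\in[0,1]$. By (3) and (10), the contribution is at least $(1-2/K)\,\mathrm{Sel}_f$.

*Resampling.* The linear terms in (10) cancel. Also
$$\frac1N\sum_{i,j}(\varphi_i-\varphi_j)^2\le\frac2{\delta N}\sum_{i,j}(X_i-X_j)(\varphi_i-\varphi_j)=\frac{4Q}\delta .$$
So the contribution is at least $-8\rho(K\delta)^{-1}\mathrm{Sel}_f\ge-8\varepsilon\,\mathrm{Sel}_f$.

*Jumps of size $z$.* The changes in $n(x)$ caused by the $N$ possible jumps have the sign of $z$. They sum to $d_z(x)$, and each has size at most $1\wedge|z|$. The bracket in $e_z$ has constant sign and integral $zf(N)$. This integral cancels the compensating drift, and it also gives
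$$\int f'(n)|d_z|\,dx\le\int e_z\,dx+|z|f(N).$$
By (10), the contribution per unit of $\nu(dz)$ is therefore at least
$$\Big(1-\frac2K\Big)\int e_z\,dx-\frac2K\,|z|(1\wedge|z|)\,f(N).$$

*Brownian motion.* The contribution is
$$\frac{\sigma^2}2\int\Big[f'(n)n''+f''(n)\sum_j\varphi'(X_j-x)^2\Big]dx .$$
Integration by parts turns the first term into the Brownian part of $\mathrm{Mut}_f$. Since $\sum_j\varphi'(X_j-x)^2\le|n'|$, the second term is at least $-\sigma^2f(N)/K$.

Finally, $\sigma^2+\int|z|(1\wedge|z|)\,\nu(dz)\le2H'(1)\le2AL$. Adding the four bounds gives
$$\mathcal A\Phi_f\ge(1-C\varepsilon)(\mathrm{Sel}_f+\mathrm{Mut}_f)-C\varepsilon Lf(N).$$
By Lemma 5,
$$\mathbb E[\mathrm{Sel}_f+\mathrm{Mut}_f]\le f(N)\,(V+C\varepsilon W). \tag{11}$$
Here $f_1(N)=\Lambda$ and $f_2(N)\le1$.

**Step 2: selection and the edge.** Define
$$\xi=\inf\{x\ge m+\delta:\ n(x)\le K\},\qquad D=\xi-m-\delta,\qquad \Omega=\sum_j(X_j-\xi)_+^2 .$$
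On $[m+\delta,\xi)$ we have $n\ge K$, and hence $n\,(f_1'+2f_2')(n)\ge1$. By (9), $\mathrm{Sel}_{f_1}+2\,\mathrm{Sel}_{f_2}\ge D^2/2$.

On $[\xi,\infty)$ we have $f_2'(n)\ge1/(4K)$ and $Q\ge(x-\xi)n$. Hence $\mathrm{Sel}_{f_2}\ge\Omega/(8K)$. Now (11) gives
$$\tfrac12\mathbb ED^2+\mathbb E\,\mathrm{Mut}_{f_1}\le LV+C\varepsilon LW,\qquad \mathbb E\Omega\le CKW. \tag{12}$$

If $D>0$, then $n(\xi)=K>0$, so some $X_j$ exceeds $\xi-\delta$. Thus in all cases $D\le\lambda\le D+\delta+\sqrt\Omega$. When $\rho\le L$ we have $K\le2\sqrt L$, and the last claim of the proposition follows.

**Step 3: individuals beyond the edge contribute little.** Fix $p\in[0,R]$ and put
$$\omega=\mathbb E\sum_jw_j(X_j-\xi)_+ ,$$
which is finite by (12). Also by (12), $\mathbb ED\le CW$, so $\mathbb E[\Psi'(p)-m]\le CW+\omega$. We have $H(p)\le CL$, $\rho\le N$ and $\sum_j w_j^2\le1$. So (7) yields
$$K\,\mathbb E\sum_jw_j^2=\varepsilon^2(L+\rho)\,\mathbb E\sum_jw_j^2\le\varepsilon^2(CW+\omega).$$
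By Cauchy–Schwarz,
$$\omega^2\le\mathbb E\Omega\cdot\mathbb E\sum_jw_j^2\le C\varepsilon^2W(W+\omega).$$
Therefore $\omega\le C\varepsilon W$.

**Step 4: a lower bound on the profile.** Let $\ell(x)=f_1(n(x))$ and
$$g(p)=\sup_{y\le\xi}\,[\ell(y)-p(\xi-y)].$$
Let $y_j$ be the minimum of $\xi$ and the $j$th largest fitness. Then $n(y_j)\ge j$, so
$$e^{p(y_j-\xi)}\le e^{g(p)}K/(K+j).$$
Summing over $j$ gives $\sum_je^{p(y_j-\xi)}\le K\Lambda e^{g(p)}$. On the other hand, Jensen's inequality gives
$$\log\sum_je^{py_j}=\Psi(p)+\log\sum_jw_je^{-p(X_j-\xi)_+}\ge\Psi(p)-p\sum_jw_j(X_j-\xi)_+ .$$
Combine the two bounds and take expectations. Using Step 3 and the definition of $u$, we obtain
$$\mathbb Eg(p)\ge L+\tfrac12Vp^2-I(p)+u(p)-p\,\mathbb ED-C\varepsilon W. \tag{13}$$

**Step 5: a lower bound on mutation.** Define the nonnegative slopes
$$b_0=-\ell',\qquad b_z(x)=\frac{\ell(x-z)-\ell(x)}z=\int_0^1b_0(x-tz)\,dt .$$
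For $f=f_1$ we have $|f''(n)|n'^2=b_0^2$ and $e_z=e^{zb_z}-1-zb_z$. Put $J_z(p)=\int(b_z(x)-p)_+\,dx$. Taylor's formula gives
$$\mathrm{Mut}_{f_1}=\int_0^\infty\Big[\sigma^2J_0(p)+\int z^2e^{pz}J_z(p)\,\nu(dz)\Big]dp .$$

Let $y\le\xi$. The interval $[y+\min(z,0),\,\xi+\max(z,0)]$ has length $\xi-y+|z|$, and the integral of $b_z$ over it is at least $\ell(y)-\ell(\xi)$. Since $\ell(\xi)\le\log2$, it follows that
$$J_z(p)\ge g(p)-1-p|z| .$$
Moreover $\int_0^Rp|z|^3e^{pz}\,dp\le Rz^2|e^{Rz}-1|$ and $R\ge1$. Hence
$$\mathrm{Mut}_{f_1}\ge\int_0^rH''(p)\,(g(p)-1)\,dp-\gamma L^2. \tag{14}$$

**Step 6: completing the square.** Insert (13) into (14) and use (4). With $H'$, $S$ and $q$ evaluated at $r$,
$$\mathbb E\,\mathrm{Mut}_{f_1}\ge LH'+VS-H'S+\tfrac12q^2-q\,\mathbb ED+\int_0^rH''u\,dp-C\varepsilon LW-\gamma L^2.$$
Substituting this into (12) gives (8). ∎

## 5. Proof of Theorem 1

The process $\tilde X(t)=TX(Tt)$ is a model of the same kind, with $\rho=T$ and
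$$\tilde H(p)=TH(Tp),\quad \tilde S(p)=S(Tp),\quad \tilde q(p)=Tq(Tp),\quad \tilde V=T^2V,\quad \tilde u(p)=u(Tp).$$
Replacing $R$ by $R/T$ leaves (2) and the value of $\gamma$ unchanged. We work with the rescaled process and drop the tildes.

Now $S(1)=L=\log(N/(1+\rho))$ and $H'(1)\ge2L$. Together with (2), this gives $1<R\le A$ and $H'(R)\le AL$. So Proposition 6 applies. By (7), the left side of (8) is nonnegative.

Take $r=R$ in (8). Since $S(R)-L\ge L/A$, we get $V\le CL+C\varepsilon W$. Hence $W\le CL$ for large $L$. The error terms in (8) are therefore at most $C\eta^2L^2$.

Define $r_-<1<r_+\le R$ by
$$S(r_\pm)=\Big(1\pm\frac{\eta}{2A}\Big)L .$$
This is possible because $\eta\le2$. We have $r_-^2\ge2S(r_-)/H'(R)\ge1/A$. Since $S'=\frac12p^2H''$, both $H'(r_+)-H'(1)$ and $H'(1)-H'(r_-)$ lie between $\eta L/C$ and $C\eta L$.

(a) Taking $r=r_\pm$ in (8) gives
$$H'(r_-)-C\eta L\le V\le H'(r_+)+C\eta L .$$
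So $|V-H'(1)|\le C\eta L\le C\eta H'(1)$.

(b) By (a), the right side of (8) at $r=r_+$ is at most $C\eta^2L^2$. Since $u$ is nonnegative and nondecreasing,
$$u(1)\,\big(H'(r_+)-H'(1)\big)\le C\eta^2L^2 .$$
Thus $0\le u\le C\eta L$ on $[0,1]$.

(c) At $r=1$ the product in (8) vanishes, so $\mathbb E(D-q(1))^2\le C\eta^2L^2$. If $\rho\le L$, then also $\mathbb E(\lambda-D)^2\le CL^{3/2}\le C\eta^2L^2$.

Undoing the rescaling proves the theorem. ∎

## 6. Proof of Corollary 2

Except in (iv), we choose $R$ so that $S(R)=2L$.

**Fixed parameters.** First let $\sigma$ and $\nu$ be as in Theorem 3, and let $z_*$ bound $|z|$ on the support of $\nu$. Then $H''$ is the sum of a positive nondecreasing function and a bounded nonnegative function. So $H''(y)\le\text{const}\cdot H''(p)$ for $y\le p$. It follows that
$$R^2H'(R)=O\Big(R^2\int_{R/2}^RH''\Big)=O(L),\qquad R=O(L^{1/3}),$$
and $\gamma\le z_*R^3H'(R)/L^2=O(L^{-2/3})$. Hence all three parts of Theorem 1 apply, with
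$$L=\log N-O(\log\log N),\qquad \eta=O(L^{-1/8}),\qquad T^2H'(T)\asymp L. \tag{15}$$

(i) Here $H''(p)=e^{(s+o(1))p}$ as $p\to\infty$, so $T\sim s^{-1}\log L$. For each fixed $a<1$ we have $H'(aT)=o(H'(T))$. Hence $L=S(T)\sim T^2H'(T)/2$, which gives the first formula.

For $\nu=U_b\delta_s+U_d\delta_{-s}$, put $y=sT$. Then
$$v=sU_be^y(1+O(\eta)),\qquad L=\frac{U_b}{2s}\,e^y\big((y-1)^2+1\big)+O(1).$$
Eliminating $y$ gives the second formula.

(ii) With $y=sT$, equation (1) reads
$$\frac U{2s}\int_0^yt^2e^t\,dt+\log(s+y)=\log(Ns).$$
Thus $y\to\infty$, $y\sim\log(Ls/U)=o(\log(Ns))$, and $L\sim\log(Ns)$. Since $H''$ increases, $R^2H'(R)\le6S(R)=12L$. Also $sR\le y+1$, so $\gamma=O(y/L)\to0$. Therefore $v\sim H'(T)\sim2s^2L/y^2$.

(iii) Here $H'(p)=\sigma^2p$, $S(p)=\sigma^2p^3/6$ and $\gamma=0$. So $R^2H'(R)=12L$, $T=(6L/\sigma^2)^{1/3}$ and $L\sim\log(N\sigma^{2/3})$. Theorem 1 gives $v\sim\sigma^2T$.

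(iv) Here $v=V-Us$, and
$$H'(y/s)=Us(1-e^{-y}),\qquad S(y/s)=\frac Us\,\Gamma(y),\qquad \Gamma(y)=1-\frac{e^{-y}}2\big((1+y)^2+1\big).$$
The function $\Gamma$ increases from $0$ to $1$.

If $\zeta<1$, then $sT\to y$, where $\Gamma(y)=\zeta$. The choice $R=2T$ satisfies (2) with a fixed $A$ and $\gamma=O(1/L)$. So $-v/s\sim Ue^{-y}$, as claimed.

If $\zeta\ge1$, fix any $y>0$. Rescale as in Section 5 with $y/s$ in place of $T$, and apply (8) with $r=R=1$. The quantity $L$ of Proposition 6 is asymptotic to $\zeta U/s$, and $\gamma=O(1/L)$. Since $\Gamma(y)<1\le\zeta$, the factor $L-S(1)$ is at least a constant multiple of $L$. In the original units, (8) therefore gives $V\ge(1-e^{-y}-o(1))Us$. As $y$ is arbitrary and $v\le0$, we get $v=o(Us)$.

(v) Here $H'(p)=Us\big((1-sp)^{-2}-1\big)$, and $S(p)\sim H'(p)/(2s^2)$ as $p\uparrow1/s$. Both $T$ and $R$ tend to $1/s$. Thus $R^2H'(R)=O(L)$ and $\gamma=O(H''(R)/L^2)=O(L^{-1/2})$. Hence $v\sim H'(T)\sim2s^2\log N$. ∎

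## 7. Proof of Theorem 3

Constants may now depend on $\sigma$ and $\nu$. Write $V_*=H'(T)$, $q_*=q(T)$ and $M_t=\int_0^tm_\tau\,d\tau$. By (15), $V\sim V_*\to\infty$.

The plan is to show that the bulk evolves deterministically for a time $r$ slightly less than $T$. The mutations acquired during that time account for almost all of the variance, and they obey a central limit theorem.

**Step 1: the position of the wave.** By (4) and Theorem 1(a),(b),
$$\mathbb E\Psi_0(T)=Tq_*+O(\eta L).$$
Since $\Psi_0(T)\ge T\lambda_0$, Theorem 1(c) gives $\mathbb E|\Psi_0(T)-Tq_*|\le C\eta L$.

By (5), the process
$$\exp\Big\{\Psi_t(T)-\Psi_0(T)-\int_0^t\big(\Psi_\tau'(T)-m_\tau+H(T)\big)d\tau\Big\}$$
is a positive local martingale. So the supremum of its logarithm has mean at most 1. Now use $\Psi'-m\le\lambda$, the identity $q_*+H(T)=TV_*$, and Theorem 1(c). We obtain a random variable $\mathcal E\ge0$ with $\mathbb E\mathcal E\le C\eta L$ such that
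$$\max_jX_j(t)\le\Psi_t(T)/T\le q_*+V_*t+\mathcal E/T\qquad(0\le t\le T). \tag{16}$$

Subtracting $\lambda_t$ gives $\mathbb E(m_t-V_*t)_+\le C\eta L/T$. Also $\mathbb E(m_t-V_*t)=(V-V_*)t=O(\eta L/T)$. Hence $\mathbb E|m_t-V_*t|\le C\eta L/T$, and
$$\mathbb E\sup_{t\le T}|M_t-V_*t^2/2|\le C\eta L. \tag{17}$$

**Step 2: the choice of $r$.** Put $\beta=L^{-1/100}$, and define $r<T$ by $H'(r)=(1-\beta)V_*$. By (4),
$$G(p):=L+\tfrac12V_*p^2-I(p)-pq_*=\tfrac12\int_p^T(y-p)^2H''(y)\,dy .$$
In particular $G$ decreases on $[0,T]$.

We claim that $H''\le CV_*(\log L)/T$ on $[0,T]$. If $\nu(0,\infty)>0$, this holds because $T=O(\log L)$ and $H''\le H''(0)+z_*H'$. Otherwise it holds because $H''$ is bounded and $V_*\ge\sigma^2T$.

The measure $H''(y)\,dy$ has mass $\beta V_*$ on $[r,T]$. By the claim, at least half of this mass lies at distance at least $\beta T/(C\log L)$ from $r$. So for large $N$,
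$$G(r)\ge\frac{\beta^3L}{C\log^2L}\ge L^{0.95}. \tag{18}$$

**Step 3: deterministic evolution up to time $r$.** For $|\theta|\le1$ and $0\le t\le r$, put
$$Y_j^\theta(t)=\exp\Big\{(r-t+\mathrm i\theta)X_j(t)+M_t+\int_0^{r-t}H(p+\mathrm i\theta)\,dp\Big\},\qquad Z_t^\theta=\sum_jY_j^\theta(t).$$
By (3) and Itô's formula, $Z^\theta$ is a local martingale. Also $|Y_j^\theta|\le Y_j^0$, because $\operatorname{Re}H(p+\mathrm i\theta)\le H(p)$.

With probability at least $1-1/L$, we have $\sup_tZ_t^0\le LZ_0^0$. Since $Z_r^0=Ne^{M_r}$, on this event
$$\log Z_0^0\ge L+M_r-\log L .$$
Combine this with (16) and (17). Uniformly in $j$ and $t\le r$,
$$\log\big(Y_j^0(t)/Z_0^0\big)\le-G(r-t)+O_P(\eta L).$$
By (15) and (18), with probability tending to one,
$$\max_j\,\sup_{t\le r}\,Y_j^0(t)/Z_0^0\le\exp(-L^{0.9}). \tag{19}$$

Next we bound the predictable quadratic variation of $Z^\theta$. A replacement involving two individuals with $X_i\ge X_j$ changes $Z^\theta$ by at most $2Y_i^0$. For each $i$, such events have total rate at most $2+\lambda_t$, because $N^{-1}\sum_j(X_i-X_j)_+\le\lambda_t$. Mutation of individual $j$ contributes at rate at most
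$$(Y_j^0)^2\Big[\sigma^2(T^2+1)+\int(1+e^{Tz_+})^2\,\nu(dz)\Big]\le L^C(Y_j^0)^2 .$$
So the quadratic variation grows at rate at most $L^C(1+\lambda_t)\,Z_t^0\max_jY_j^0(t)$.

We have $\mathbb E\int_0^r(1+\lambda_t)\,dt=O(L)$. By (19), the predictable quadratic variation of $Z^\theta/Z_0^0$ on $[0,r]$ tends to zero in probability. Lenglart's inequality gives $(Z_r^\theta-Z_0^\theta)/Z_0^0\to0$ in probability, for any deterministic sequence $\theta=\theta_N\in[-1,1]$. Applying this with $\theta$ and with $0$, we get
$$\frac1N\sum_je^{\mathrm i\theta X_j(r)}=\frac{Z_r^\theta}{Z_r^0}=\Big(\sum_jw_je^{\mathrm i\theta X_j(0)}\Big)\exp\Big\{\int_0^r\big[H(p+\mathrm i\theta)-H(p)\big]dp\Big\}+o_P(1), \tag{20}$$
where $w_j=e^{rX_j(0)-\Psi_0(r)}$.

**Step 4: the Gaussian limit.** Fix $k\in\mathbb R$ and take $\theta=k/\sqrt V$. Since the jumps are bounded, the integral in (20) equals
$$\mathrm i\theta H(r)-\tfrac12\theta^2H'(r)+O\big(|\theta|^3H'(r)\big)=\mathrm i\theta H(r)-\tfrac12k^2+o(1).$$
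Let $\phi_N$ be the characteristic function of the standardized population at time $r$. Then
$$\phi_N(k)=\chi_N(k)\,e^{-k^2/2}+o_P(1),\qquad \chi_N(k)=\sum_jw_je^{\mathrm ik(X_j(0)+H(r)-m_r)/\sqrt V}.$$

It remains to show that $\chi_N(k)\to1$. Since $\mathbb E\operatorname{var}=V$, we have $\mathbb E\operatorname{Re}\phi_N(k)\ge1-k^2/2$. So for $|k|\le1$,
$$\limsup_N\mathbb E[1-\operatorname{Re}\chi_N(k)]\le1-(1-k^2/2)e^{k^2/2}\le k^4 .$$
Every characteristic function $\chi$ satisfies
$$1-\operatorname{Re}\chi(k)\le d^2\big(1-\operatorname{Re}\chi(k/d)\big)$$
for all integers $d\ge1$. Hence, for any $k$ and any integer $d>|k|$, the limit superior is at most $k^4/d^2$. Letting $d\to\infty$ shows that it is zero.

Thus $\phi_N(k)\to e^{-k^2/2}$ in probability for every $k$. This proves weak convergence in probability. It follows that $(1-\operatorname{var}/V)_+\to0$ in probability. Since $\mathbb E\operatorname{var}/V=1$, we conclude that $\operatorname{var}/V\to1$ in mean. ∎

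## 8. Proof of Theorem 4

When $\sigma=0$, the centred process returns to the state $0$ in finite mean time. At each visit, with a fixed positive probability, the next $N-1$ events are that individual 1 replaces all the others. At that moment all individuals carry the same mutations. These regeneration times split the process into i.i.d. cycles of finite mean length. So $F$ exists by the renewal–reward theorem.

Let $h$ be bounded and measurable. For individual $j$ at time $t$, let $X_{j,t}(\tau)$ be the fitness of its ancestor at time $\tau$. Let $h_{j,t}$ be the sum of $h(z)$ over the mutations on its ancestral line during $[0,t]$. By (3),
$$\sum_j\exp\Big\{TX_j(t)+h_{j,t}-\int_0^t\big(X_{j,t}(\tau)-m_\tau\big)d\tau-tH(T)-t\int(e^h-1)\,d\nu_T\Big\}$$
is a nonnegative local martingale. It is therefore almost surely bounded.

Use $X_{j,t}(\tau)-m_\tau\le\lambda_\tau$, take logarithms, divide by $t$, and let $t\to\infty$ along the regeneration times. This gives
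$$\int h\,dF-\int(e^h-1)\,d\nu_T\le\mathbb E\lambda+H(T)-TV\le C\Delta ,$$
where the last inequality is Theorem 1(a),(c).

Take $h=\pm\theta\mathbf 1_B$ with $0<\theta\le1$. Then
$$|F(B)-\nu_T(B)|\le C\Delta/\theta+\theta\,\nu_T(B).$$
Optimizing over $\theta$ proves the first claim.

In the setting of Corollary 2(i), we have $H'(T)\le z_*(\nu_T(\mathbb R)+\nu(\mathbb R))$ and $T=O(\log L)$. By (15), $\Delta/\nu_T(\mathbb R)=O(\eta T)\to0$. This proves the second claim. ∎
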